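\documentclass[a4paper,10pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\mbC}{\mathbb{C}}
\newcommand{\mbP}{\mathbb{P}}
\newcommand{\mbQ}{\mathbb{Q}}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\mcN}{\mathcal{N}}
\newcommand{\mcS}{\mathcal{S}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\pr}{pr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Surfaces not dominated by smooth hypersurfaces]{Simply connected surfaces \\ not dominated by smooth hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no smooth hypersurface admits a dominant rational map to a very general complete intersection surface, provided the type of the latter is different from $(d)$, $(2,d)$ and $(2,2,2)$. In particular, smooth hypersurfaces do not dominate all simply connected surfaces. The obstruction is a one-cycle on the square of the surface, which we detect by specializing to a complete intersection containing a line.
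\end{abstract}


\maketitle

\section{Introduction}

Our main purpose is to establish the following restriction on the surfaces which are rational images of smooth hypersurfaces. The type $(d_1,\dots,d_r)$ of a complete intersection is always written so that $2\le d_1\le\dots\le d_r$.

\begin{theorem}\label{thm:main}
Let $S\subset\mbP^{r+2}$ be a very general complete intersection surface whose type is not of the form $(d)$, $(2,d)$ or $(2,2,2)$. Let $W$ be a cellular projective manifold, and let $Y\subset W$ be an irreducible ample divisor with at worst rational singularities. Then there is no dominant rational map $Y\dashrightarrow S$.
\end{theorem}

A projective manifold is \emph{cellular} if it has a filtration by closed subsets whose successive differences are disjoint unions of affine spaces. Projective spaces, rational homogeneous spaces and projective toric manifolds are all cellular. No bound is imposed on the dimension of $Y$, on its degree, or on the degree of the map.

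The problem of dominating arbitrary varieties by varieties of a simple kind goes back to Grothendieck, who asked whether products of curves suffice. Serre showed that they do not, and Hodge-theoretic obstructions were found by Deligne \cite{Del72} and Schoen \cite{Sch96}. In positive characteristic, van Dobben de Bruyn \cite{vDB21} proved that liftable varieties do not suffice either.

It is natural to ask the same question for hypersurfaces. Some assumption on the singularities is needed, because generic projection makes every variety birational to a hypersurface. For smooth hypersurfaces there is an elementary obstruction: they carry no holomorphic forms of intermediate degree. Thus they dominate neither an irregular surface, nor a simply connected threefold such as the product of a $K3$ surface and a line. This argument says nothing about simply connected surfaces, and we are not aware of any earlier example of such a surface which is not dominated by a smooth hypersurface. Theorem~\ref{thm:main} provides examples of Picard number one, the simplest being the following.

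\begin{corollary}\label{cor:cubics}
Let $S\subset\mbP^4$ be the intersection of two cubics whose coefficients are algebraically independent over $\mbQ$. Then $S$ is a smooth simply connected surface, and no smooth hypersurface in any projective space dominates $S$.
\end{corollary}

Indeed, these pairs of cubics form a single orbit under the field automorphisms of $\mbC$. The orbit contains very general pairs, and the conclusion is invariant under such automorphisms.

\begin{remark}
The types $(d)$ and $(2,d)$ have to be excluded from Theorem~\ref{thm:main}, since then $S$ is itself an ample divisor in $\mbP^3$ or in a smooth quadric. The only type which we leave undecided is therefore $(2,2,2)$. We also do not know whether a very general surface of type $(2,d)$, $d\ge 3$, is dominated by a smooth surface in $\mbP^3$.
\end{remark}

Our second result, on which the first one rests, concerns zero-cycles. Write $H$ for the hyperplane class. If $S$ is a smooth surface in $\mbP^3$, then for every divisor $L$ the product $H\cdot L$ is a multiple of $H^2$ in the Chow group $\CH_0(S)$ with rational coefficients. The same holds on $K3$ surfaces, by Beauville and Voisin \cite{BV04}. We show that in higher codimension it fails already for a line.

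\begin{theorem}\label{thm:line}
Fix a type which is not of the form $(d)$, $(2,d)$ or $(2,2,2)$, and a line $\ell\subset\mbP^{r+2}$. Let $S$ be very general among the complete intersections of this type containing $\ell$. Then $S$ is smooth, and the classes $H\cdot\ell$ and $H^2$ are linearly independent in $\CH_0(S)$.
\end{theorem}

To pass from these special surfaces to very general ones, we use the class
$$
\Gamma_S=(\deg S)\,\Delta_*H-H\times H^2-H^2\times H\in\CH_1(S\times S),
$$
where $\Delta$ is the diagonal embedding. It is an analogue for surfaces of the Faber--Pandharipande cycle on the square of a curve, studied by Green and Griffiths \cite{GG03}.

\begin{corollary}\label{cor:gamma}
Let $S$ be a very general complete intersection surface. Then $\Gamma_S=0$ if and only if the type of $S$ is of the form $(d)$, $(2,d)$ or $(2,2,2)$.
\end{corollary}

The strategy for Theorem~\ref{thm:line} is to spread out a relation between zero-cycles, and to control it by a Noether--Lefschetz theorem over the hypersurfaces of the parameter space. We take it from O'Grady \cite{OGr16}, who used it to find surfaces in $\mbP^3$ with many independent products of divisors. He works with surfaces in threefolds with trivial Chow groups, and in $\mbP^3$ the relation which we want to disprove always holds. The infinitesimal part of our argument follows the method of Green \cite{Gre88}.

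\subsection{Notation and conventions}\label{sec:notation}

The ground field is $\mbC$. All Chow groups have rational coefficients, and we refer to \cite{Ful98} for their basic properties. A property holds for a \emph{very general} point of a variety if it holds outside a countable union of proper closed subsets. If $Y$ is a projective surface, a class in $\CH_1(Y\times Y)$ is called \emph{decomposable} if it is a sum of classes of the form $a\times z$ and $z\times a$, with $a\in\CH_1(Y)$ and $z\in\CH_0(Y)$.

We shall use the following standard fact about cycles in families.

\begin{lemma}[see {\cite[Section 3.1]{Voi14}}]\label{lem:spread}
Let $\mathcal X\to T$ be a smooth projective morphism onto a smooth irreducible variety, and let $Z$ be a cycle class on $\mathcal X$. The set of points $t\in T$ such that $Z$ restricts to zero in the Chow group of $\mathcal X_t$ is a countable union of closed subsets. If this set is all of $T$, then $Z$ restricts to zero on the generic fiber.
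\end{lemma}

\section{Proof of Theorem \ref{thm:main}}

The obstruction to domination is given by the next statement.

\begin{proposition}\label{prop:core}
Let $S$ be a smooth projective surface with $p_g(S)>0$. Suppose that there is a dominant rational map $Y\dashrightarrow S$, with $Y\subset W$ as in Theorem~\ref{thm:main}. Then there is a divisor class $c$ on $S$, not numerically trivial, such that $\Delta_*c$ is decomposable.
\end{proposition}

Before proving it, we explain how it combines with Corollary~\ref{cor:gamma} to give the theorem. We need a short computation.

\begin{lemma}\label{lem:action}
Let $S$ be a smooth surface in a projective space, and suppose that $\Delta_*H=H\times a+b\times H$ for some $a,b\in\CH_0(S)$. Then $\Gamma_S=0$, and $H\cdot L$ is a multiple of $H^2$ in $\CH_0(S)$ for every divisor $L$.
\end{lemma}

\begin{proof}
Intersect both sides with $\pr_1^*L$ and push forward by $\pr_2$. This gives
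$$
H\cdot L=\deg(H\cdot L)\,a\quad\text{in }\CH_0(S).
$$
The choice $L=H$ shows that $a=H^2/\deg S$. Exchanging the two factors, we get the same value for $b$, and both assertions follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By adjunction $K_S\simeq\mcO_S(k)$ with $k=\sum(d_i-1)-3$. Our assumption on the type gives $k\ge1$, so that $p_g(S)>0$. By the Noether--Lefschetz theorem \cite{Del73}, a very general complete intersection surface with $p_g>0$ has its Picard group generated by $H$.

Suppose that $Y$ dominates $S$. The class $c$ of Proposition~\ref{prop:core} is then a non zero multiple of $H$, so $\Delta_*H$ is decomposable. Since $\CH_1(S)=\mbQ H$, this means that $\Delta_*H=H\times a+b\times H$ for suitable zero-cycles $a$ and $b$. Lemma~\ref{lem:action} yields $\Gamma_S=0$, contradicting Corollary~\ref{cor:gamma}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:core}]
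Choose a resolution $\sigma\colon\tilde Y\to Y$ on which the given map becomes a surjective morphism $\phi\colon\tilde Y\to S$.

We first check that $\dim W=3$. Clearly $\dim W\ge3$. The cohomology of a cellular manifold is spanned by algebraic classes \cite[Example 19.1.11]{Ful98}, so $H^2(W,\mcO_W)=0$. If $\dim W\ge4$, Kodaira vanishing gives $H^3(W,\mcO_W(-Y))=0$, and hence $H^2(Y,\mcO_Y)=0$. As the singularities of $Y$ are rational, $\tilde Y$ would then have no non zero holomorphic $2$-form. This is impossible, since we can pull one back from $S$.

Thus $Y$ is a normal surface, and $\sigma$ is an isomorphism over the complement $Y^0$ of a finite set. Since $R^1\sigma_*\mcO_{\tilde Y}=0$, the curves $C_1,\dots,C_m$ contracted by $\sigma$ are isomorphic to $\mbP^1$. Let $A$ be the class of the ample line bundle $\mcO_W(Y)|_Y$. By Lemma~\ref{lem:cellular} in the Appendix, $\Delta_*A$ is decomposable on $Y\times Y$. Restrict such a decomposition to $Y^0\times Y^0$, and take closures in $\tilde Y$ of the cycles which appear in it. We obtain a decomposable class $\theta\in\CH_1(\tilde Y\times\tilde Y)$ such that $\Delta_*\sigma^*A-\theta$ vanishes on $Y^0\times Y^0$.

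By the localization sequence, this difference is a sum of classes coming from the threefolds $C_j\times\tilde Y$ and $\tilde Y\times C_j$. All such classes are decomposable, because
$$
\CH_1(\mbP^1\times\tilde Y)=\bigl([\mbP^1]\times\CH_0(\tilde Y)\bigr)\oplus\bigl([\mathrm{pt}]\times\CH_1(\tilde Y)\bigr).
$$
Therefore $\Delta_*\sigma^*A$ is decomposable.

Now set $c=\phi_*\sigma^*A$. Proper push-forward commutes with exterior products, so $\Delta_*c=(\phi\times\phi)_*\Delta_*\sigma^*A$ is decomposable. Finally, if $H$ is ample on $S$, then $\sigma^*A$ and $\phi^*H$ are both nef and big. The Hodge Index Theorem gives $\deg(c\cdot H)=\deg(\sigma^*A\cdot\phi^*H)>0$.
\end{proof}

\section{Proof of Theorem \ref{thm:line}}

In this section we determine all the relations between $H^2$, $H\cdot\ell$ and $\ell^2$ on the generic complete intersection containing $\ell$. Put $N=r+2$ and $k=\sum(d_i-1)-3$. By the assumption on the type we have $r\ge2$, and $d_1\ge3$ if $r=2$. Moreover
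\begin{equation}\label{eq:k}
k\ge1\quad\text{and}\quad k\ge d_r-d_1.
\end{equation}
For the second inequality, note that $k-(d_r-d_1)=\sum_{i<r}(d_i-1)+d_1-4$.

Let $R=\mbC[s_0,s_1,y_0,\dots,y_r]$ be the homogeneous coordinate ring of $\mbP^N$, with coordinates chosen so that $I=(y_0,\dots,y_r)$ is the ideal of $\ell$. Our parameter space is the affine space
$$
P=I_{d_1}\oplus\dots\oplus I_{d_r}.
$$
For $F=(F_1,\dots,F_r)\in P$, let $S_F\subset\mbP^N$ be its zero scheme. Let $U\subset P$ be the open set where $S_F$ is a smooth surface; we shall see below that it is not empty.

Let $V$ be the blow-up of $\mbP^N$ along $\ell$, with exceptional divisor $E$. Projection from $\ell$ embeds $V$ in $\mbP^N\times\mbP^r$ and makes it a $\mbP^2$-bundle over $\mbP^r$. The two hyperplane classes are $H$ and $H-E$. Since $r\ge2$, the projective bundle formula shows that $H^2$, $H\cdot E$, $E^2$ form a basis of $\CH^2(V)$.

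We regard the elements of $I_{d_i}$ as sections of $A_i=\mcO_V(d_iH-E)$. They are the restrictions of the forms of bidegree $(d_i-1,1)$ on $\mbP^N\times\mbP^r$, so they embed $V$. Consider
$$
\mcS=\{(v,F)\in V\times P\mid F(v)=0\},\qquad \pi\colon\mcS\to P.
$$
This is a vector bundle over $V$. Hence it is smooth, of dimension $\dim P+2$, and
\begin{equation}\label{eq:basis}
\CH^2(\mcS)=\mbQ\,H^2\oplus\mbQ\,(H\cdot E)\oplus\mbQ\,E^2.
\end{equation}
If $F\in U$, then near each point of $\ell$ the ideal of $\ell$ is generated by $F_1,\dots,F_r$ and one further function. It follows that $\pi^{-1}(F)$ maps isomorphically onto $S_F$, and that $E$ restricts to $\ell$.

We begin by discarding the most degenerate fibers.

\begin{lemma}\label{lem:open}
There is an open set $P^0\subset P$ over which $\pi$ is flat with integral fibers, and such that the complements of $P^0$ in $P$ and of $\mcS^0=\pi^{-1}(P^0)$ in $\mcS$ have codimension at least three.
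\end{lemma}

\begin{proof}
Let $\Sigma$ be the variety of triples $(v,[\lambda],F)$ such that $\lambda$ is a non zero linear form on the fiber of $\bigoplus A_i$ at $v$, and
$$
F(v)=0,\qquad\lambda\circ d_vF=0.
$$
These are $r+N$ independent linear conditions on $F$, because each $I_{d_i}$ embeds $V$. The pairs $(v,[\lambda])$ form a projective variety of dimension $N+r-1$. So $\Sigma$ is irreducible of dimension $\dim P-1$, and proper over $P$. Its image in $\mcS$ is the critical locus of $\pi$, which therefore has codimension at least three.

In the chart $y_0=1$, consider the equations
$$
F_1=s_0,\qquad F_i=y_{i+1}\quad(1<i<r),\qquad F_r=s_1y_1+y_2^2.
$$
Their homogenizations in degrees $d_i$ define a point of $P$. In this chart the zero locus has a single singular point, where the Jacobian matrix has rank $r-1$. Hence some fiber of $\Sigma\to P$ has an isolated point. By semicontinuity, the union of the positive dimensional components of the fibers is a proper closed subset of $\Sigma$. Its image in $P$ thus has dimension at most $\dim P-3$. We define $P^0$ as the complement of this image.

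A fiber of $\pi$ over $P^0$ is a complete intersection of ample divisors in $V$, and is smooth of dimension two outside a finite set. It is thus connected and normal, hence integral. Flatness follows, since $\mcS$ and $P$ are smooth. Lastly, $\pi$ is smooth outside a subset of codimension at least three, so $\pi^{-1}(P\setminus P^0)$ has codimension at least three as well.
\end{proof}

In particular $\CH^2(\mcS^0)=\CH^2(\mcS)$. Let $\mcS_\eta$ be the generic fiber of $\pi$. For an irreducible hypersurface $D\subset P$, let $\mcS_{\mbC(D)}$ be the fiber over the generic point of $D$, and set
$$
\delta(D)=\dim_{\mbQ}\,\CH_1\bigl(\mcS_{\mbC(D)}\bigr)/\langle H,E\rangle.
$$

\begin{lemma}\label{lem:kernel}
The kernel of the restriction map $\CH^2(\mcS)\to\CH^2(\mcS_\eta)$ has dimension at most $\sum_D\delta(D)$.
\end{lemma}

\begin{proof}
We work over $P^0$. By Lemma~\ref{lem:open}, the preimage of a subvariety $Z\subsetneq P^0$ is integral, with class $\pi^*[Z]$. This class is zero, because $P^0$ is open in an affine space.

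Put $\mcS_D=\pi^{-1}(D\cap P^0)$. By localization, the kernel is the sum over all $D$ of the images of the push-forward maps
$$
\CH_{\dim P}(\mcS_D)\longrightarrow\CH^2(\mcS^0).
$$
A prime divisor of $\mcS_D$ which does not dominate $D$ is the preimage of a subvariety of $P^0$, so it is sent to zero. Hence the map factors through $\CH_1(\mcS_{\mbC(D)})$. The restrictions of $H$ and $E$ are sent to $H\cdot[\mcS_D]$ and $E\cdot[\mcS_D]$, which vanish because $[\mcS_D]=0$. So the image has dimension at most $\delta(D)$.
\end{proof}

Next, we describe the complement of $U$. Given $x\in\mbP^N$ and a non zero linear form $\lambda$ on the fiber of $\bigoplus\mcO(d_i)$ at $x$, set
$$
P_{x,\lambda}=\{F\in P\mid F(x)=0,\ \lambda\circ d_xF=0\}.
$$
This subspace has codimension $N+r$ if $x\notin\ell$, and codimension $r+1$ if $x\in\ell$. Let $Q_0$ and $Q_1$ be the varieties of pairs $(x,[\lambda])$ with $x\notin\ell$ and with $x\in\ell$, respectively. Their dimensions are $N+r-1$ and $r$. The spaces $P_{x,\lambda}$ form vector bundles $\Sigma_0\to Q_0$ and $\Sigma_1\to Q_1$, both of total dimension $\dim P-1$. If $D_0$ and $D_1$ denote the closures of their images in $P$, then
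$$
P\setminus U=D_0\cup D_1.
$$
Thus $U$ is not empty, and an irreducible hypersurface of $P$ either meets $U$ or is one of $D_0$, $D_1$.

\begin{lemma}\label{lem:singular}
Let $D\subset P$ be an irreducible hypersurface. If $D=D_0$ then $\delta(D)=0$, and if $D=D_1$ then $\delta(D)\le1$.
\end{lemma}

\begin{proof}
Say $D=D_j$, and put $K=\mbC(Q_j)$ and $K'=\mbC(\Sigma_j)$. By dimension, $K'$ is a finite extension of $\mbC(D)$. Let $T$ be the base change of $\mcS_{\mbC(D)}$ to $K'$. Push-forward maps $\CH_1(T)/\langle H,E\rangle$ onto $\CH_1(\mcS_{\mbC(D)})/\langle H,E\rangle$, so it is enough to bound the dimension of the former.

Let $(x,[\lambda])$ be the generic point of $Q_j$, and let $P'=P_{x,\lambda}\subset P\otimes K$. Then $T$ is the zero scheme in $V_{K'}$ of the generic element of $P'$. Suppose that $B\subset V_K$ is a closed subset outside which $P'$ generates $\bigoplus A_i$. The incidence variety in $(V_K\setminus B)\times P'$ is a vector bundle over $V_K\setminus B$, so its divisor class group is generated by $H$ and $E$. The same is then true of its generic fiber over $P'$, which is $T\setminus B$. Therefore
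\begin{equation}\label{eq:B}
\CH_1(T)/\langle H,E\rangle\quad\text{is a quotient of}\quad\CH_1(T\cap B).
\end{equation}

Assume $j=0$. After a change of coordinates over $K$ preserving $\ell$, we may suppose that $y_0$ is the only coordinate which does not vanish at $x$. Take for $B$ the fiber of $V_K\to\mbP^r_K$ through $x$; it is a plane with coordinates $s_0,s_1,y_0$. Consider the forms $y_mf$, with $1\le m\le r$, $\deg f=d_i-1$ and $f(x)=0$. They are singular at $x$, and as sections of $A_i$ they have no common zero outside $B$. So \eqref{eq:B} applies.

We claim that $P'$ contains an element $F$ with
$$
F_1=y_0s_0^{d_1-1},\qquad F_2=y_0s_1^{d_2-1}.
$$
If $r=2$, then $d_1\ge3$ and both forms are singular at $x$. If $r\ge3$, both forms vanish at $x$, and the third component of the generic $\lambda$ is non zero. We can then choose $F_3$ vanishing at $x$, with the differential required by $\lambda\circ d_xF=0$, and put $F_i=0$ for $i>3$. This proves the claim. The zero scheme of such an $F$ meets $B$ only at $x$. By semicontinuity $T\cap B$ is finite, and so $\delta(D)=0$.

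Assume now $j=1$, and take for $B$ the fiber $\mbP^r_K$ of $E$ over $x$. The forms $y_mf$, with $0\le m\le r$, $\deg f=d_i-1$ and $f(x)=0$, are singular at $x$ and generate $A_i$ outside $B$. So \eqref{eq:B} applies again. Write $F_i=\sum_m f_{im}\,y_m$. The restriction of $F_i$ to $B$ is the linear form $\sum_mf_{im}(x)\,y_m$, and $F$ lies in $P'$ exactly when these $r$ linear forms satisfy the relation $\lambda$. For the generic element of $P'$ they span a space of dimension $r-1$. Hence $T\cap B$ is a line, and $\delta(D)\le1$.
\end{proof}

The remaining hypersurfaces are dealt with by a Noether--Lefschetz argument. This is where the inequalities \eqref{eq:k} are used.

\begin{lemma}\label{lem:NL}
If the irreducible hypersurface $D\subset P$ meets $U$, then $\delta(D)=0$.
\end{lemma}

\begin{proof}
Let $L$ be a line bundle on $\mcS_{\mbC(D)}$, and extend it to the family over a smooth dense open set $D'\subset D\cap U$. Fix $F\in D'$, write $S=S_F$, and let $\gamma\in H^1(S,\Omega^1_S)$ be the class of $L|_S$. It suffices to show that $\gamma$ is a linear combination of the classes of $H$ and $\ell$. Indeed, the coefficients are then rational, so a combination $mL-aH-bE$ with $m>0$ has trivial first Chern class on the fibers over $D'$. These fibers are simply connected, so this line bundle is trivial on all of them, and hence on the generic one.

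Let $\mcN=\bigoplus\mcO_S(d_i)$ be the normal bundle of $S$, and put $M=\bigoplus R_{d_i+k}$. Complete intersections are projectively normal, so $M$ maps onto $H^0(S,\mcN(k))$. Composing with the connecting map of the normal bundle sequence, we get
$$
\partial\colon M\longrightarrow H^1(S,T_S(k)).
$$
As $K_S\simeq\mcO_S(k)$, the target is Serre dual to $H^1(S,\Omega^1_S)$. For $\xi\in H^1(S,\Omega^1_S)$, define a linear form on $M$ by $\Phi_\xi(q)=\langle\partial q,\xi\rangle$. It has the following properties.
\begin{itemize}
\item[(i)] It vanishes on the tuples all of whose components lie in $(F_1,\dots,F_r)$. It also vanishes on the tuples $g\,\partial F/\partial z$, where $z$ is a coordinate and $g\in R_{k+1}$, since these come from $H^0(S,T_{\mbP^N}(k)|_S)$.
\item[(ii)] We have $\Phi_\xi=0$ if and only if $\xi$ is a multiple of the class of $H$. In fact, by duality, $\Phi_\xi=0$ means that $\xi$ comes from $H^1(S,\Omega^1_{\mbP^N}|_S)$. By the Euler sequence, this group is spanned by the hyperplane class.
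\item[(iii)] If $\xi$ is the class of a line bundle which extends to the first order deformation of $S$ given by $u\in P$, then $\Phi_\xi(gu)=0$ for all $g\in R_k$. This holds because $\partial(gu)$ is, up to sign, $g$ times the Kodaira--Spencer class of $u$, whose contraction with $\xi$ vanishes in $H^2(S,\mcO_S)$.
\end{itemize}
Let $M_\ell=\bigoplus I_{d_i+k}\subset M$. This subspace is spanned by the products $gu$ with $g\in R_k$ and $u\in P$.

We claim that $\Phi_\gamma$ vanishes on $M_\ell$. Suppose not. By (iii), $\Phi_\gamma(gu)=0$ whenever $u$ lies in the hyperplane $T_FD'\subset P$. Hence
\begin{equation}\label{eq:rankone}
\Phi_\gamma(gu)=\alpha(u)\,\mu(g),\qquad u\in P,\ g\in R_k,
\end{equation}
for some non zero linear forms $\alpha$ and $\mu$. Since all $d_i\ge2$, we can find $u_0\in\bigoplus I_{d_i-1}$ and $z\in R_1$ with $\alpha(zu_0)\ne0$. The linear form $w\mapsto\alpha(wu_0)$ on $R_1$ is evaluation at a non zero vector $x\in\mbC^{N+1}$. We also write $x$ for the corresponding point of $\mbP^N$, and $\mathfrak m\subset R$ for its ideal. For $w\in\mathfrak m_1$ and $g\in R_{k-1}$, equation \eqref{eq:rankone} gives
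$$
\alpha(zu_0)\,\mu(wg)=\Phi_\gamma(zwgu_0)=\alpha(wu_0)\,\mu(zg)=0.
$$
So $\mu$ vanishes on $\mathfrak m_k$. Both $\mathfrak m$ and $I$ are generated by linear forms, and we conclude that
\begin{equation}\label{eq:mI}
\Phi_\gamma\ \text{vanishes on}\ \textstyle\bigoplus(\mathfrak m I)_{d_i+k}.
\end{equation}
There are now two cases.

Suppose first that $x\in S$. The Jacobian matrix of $F$ has rank $r$ at $x$. Therefore every $q\in\bigoplus R_{d_i+k-1}$ is the sum of a tuple vanishing at $x$ and of tuples $g\,\partial F/\partial z$, with $g\in R_k$ and $z$ a coordinate. By (i) and \eqref{eq:mI}, we get $\Phi_\gamma(y_mq)=0$ for $0\le m\le r$. These elements span $M_\ell$, a contradiction.

Suppose instead that $x\notin S$, say $F_j(x)\ne0$. By \eqref{eq:k} we have $d_i+k\ge d_j$ for all $i$. Given $q\in M_\ell$, we can thus subtract a multiple of $F_j$ from each component so as to make it vanish at $x$. By (i) this does not change $\Phi_\gamma(q)$, and the new components lie in $\mathfrak m\cap I$. Since $x\notin\ell$, we may assume that $\mathfrak m=(s_0,s_1,y_1,\dots,y_r)$. An inspection of monomials then shows that $\mathfrak m\cap I$ and $\mathfrak m I$ agree in all degrees at least two. So $\Phi_\gamma(q)=0$ by \eqref{eq:mI}, which is again a contradiction. The claim is proved.

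It follows that $\Phi_\gamma$ factors through $M/M_\ell=H^0(\ell,\mcN(k)|_\ell)$. By the Euler sequence on $\ell$, the twisted vector fields $g\,\partial/\partial z$ with $g\in R_{k+1}$ span $H^0(\ell,T_{\mbP^N}(k)|_\ell)$. So, by (i), $\Phi_\gamma$ even factors through the cokernel of
$$
H^0(\ell,T_{\mbP^N}(k)|_\ell)\longrightarrow H^0(\ell,\mcN(k)|_\ell).
$$
This cokernel embeds in $H^1(\ell,T_S(k)|_\ell)$. By adjunction, the normal bundle of $\ell$ in $S$ is $\mcO_\ell(-k-2)$. Thus $T_S(k)|_\ell$ is an extension of $\mcO_\ell(-2)$ by $\mcO_\ell(k+2)$, and the cokernel has dimension at most one.

On the other hand, the line bundle $\mcO_S(\ell)$ extends over all of $U$. By (iii), $\Phi_{[\ell]}$ vanishes on $M_\ell$, so it factors through the same cokernel. It is non zero by (ii), because $\ell$ has negative self-intersection. Hence $\Phi_\gamma=b\,\Phi_{[\ell]}$ for some $b\in\mbC$. By (ii) once more, $\gamma-b[\ell]$ is a multiple of the class of $H$.
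\end{proof}

We can now put the pieces together.

\begin{proof}[Proof of Theorem \ref{thm:line}]
By Lemmas \ref{lem:kernel}, \ref{lem:singular} and \ref{lem:NL}, the kernel of $\CH^2(\mcS)\to\CH^2(\mcS_\eta)$ has dimension at most one. It contains the class
$$
E^2+(k+2)\,H\cdot E,
$$
since the normal bundle of $\ell$ in $\mcS_\eta$ is $\mcO_\ell(-k-2)$. This class is non zero by \eqref{eq:basis}, so it spans the kernel. Using \eqref{eq:basis} again, we see that
$$
Z=d_1\cdots d_r\,(H\cdot E)-H^2
$$
is non zero on $\mcS_\eta$. By Lemma~\ref{lem:spread}, applied over $U$, it is non zero on a very general $S_F$. For degree reasons, any linear relation between $H\cdot\ell$ and $H^2$ in $\CH_0(S_F)$ is a multiple of $Z|_{S_F}=0$. Hence these two classes are independent.
\end{proof}

It remains to deduce Corollary~\ref{cor:gamma}, which also completes the proof of Theorem~\ref{thm:main}.

\begin{proof}[Proof of Corollary \ref{cor:gamma}]
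The smooth complete intersections of a given type are parametrized by an open subset of $\bigoplus R_{d_i}$. The classes $\Gamma_S$ are the restrictions of a single class on the fiber square of the universal family. By Lemma~\ref{lem:spread}, the locus where $\Gamma_S=0$ is a countable union of closed subsets.

Suppose that the type is not one of those listed. By Lemma~\ref{lem:action}, the surfaces of Theorem~\ref{thm:line} have $\Gamma_S\ne0$. So all these closed subsets are proper, and $\Gamma_S\ne0$ for very general $S$.

If the type is $(d)$ or $(2,d)$, a general $S$ is a divisor in a threefold $W$ which is $\mbP^3$ or a smooth quadric. In both cases $W$ is cellular and $H$ generates its Chow ring. By Lemma~\ref{lem:cellular}, $\Delta_*H$ is then a combination of $H\times H^2$ and $H^2\times H$. If the type is $(2,2,2)$, then $S$ is a $K3$ surface, and $\Delta_*H=H\times o+o\times H$ for a zero-cycle $o$ by \cite[Proposition 2.6]{BV04}. In all these cases Lemma~\ref{lem:action} gives $\Gamma_S=0$.
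\end{proof}

\section{Appendix: Divisors in cellular threefolds}

The following consequence of the self-intersection formula is well known for smooth hypersurfaces in projective space. We have applied it to singular divisors in other threefolds, so we include the argument.

\begin{lemma}\label{lem:cellular}
Let $W$ be a cellular projective threefold, let $\iota\colon Y\hookrightarrow W$ be a prime divisor, and let $A\in\CH_1(Y)$ be the class of $\mcO_W(Y)|_Y$. Then there are homogeneous classes $\alpha_j,\beta_j$ in the Chow ring of $W$ such that
$$
\Delta_*A=\sum_j\iota^*\alpha_j\times\iota^*\beta_j\quad\text{in }\CH_1(Y\times Y).
$$
In particular, $\Delta_*A$ is decomposable.
\end{lemma}

\begin{proof}
As $W$ is cellular, exterior products span the Chow groups of $W\times W$ \cite[Example 1.10.2]{Ful98}. So the class of the diagonal of $W$ can be written as $\sum_j\alpha_j\times\beta_j$. Apply to this equality the Gysin maps of the two inclusions of Cartier divisors
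$$
Y\times Y\subset Y\times W\subset W\times W.
$$
The product $\alpha_j\times\beta_j$ is sent to $\iota^*\alpha_j\times\iota^*\beta_j$. The diagonal of $W$ meets $Y\times W$ properly, along the diagonal of $Y$. The latter is contained in the divisor $Y\times Y$, whose line bundle restricts on it to $\mcO_W(Y)|_Y$. The second Gysin map therefore sends it to $\Delta_*A$.
\end{proof}

\end{document}
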